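\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor,mdframed,algorithm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=violet]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newmdenv[backgroundcolor=gray!20,hidealllines=true]{graybox}

\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\otilde}{\widetilde{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

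\title{An Optimal $O(\sqrt{d}\log d)$ One-Sided Non-Adaptive Monotonicity Tester\\
for Boolean Functions on $d$-Dimensional Hypergrids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the non-adaptive query complexity of testing whether a Boolean function
$f:[n]^d\to\{0,1\}$ is monotone. For general $n$, the best known tester is due to
[Black-Chakrabarty-Seshadhri, FOCS 2023] and makes $\eps^{-2}d^{1/2+O(1/\log\log d)}$ queries.
For $n=2$, [Khot-Minzer-Safra, FOCS 2015] achieve $\otilde(\eps^{-2}\sqrt d)$.
It has been open whether the latter bound extends to all hypergrids, and the logarithmic
factors have been undetermined even for $n=2$.
\smallskip

We give a non-adaptive, one-sided tester making $O(\eps^{-2}\sqrt d\log d)$ queries for every $n$,
and more generally for every product measure on $\RR^d$. We also prove that the logarithm is needed.
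For every $n\ge2$, and every $\eps$ between $d^{-1/2+\Omega(1)}$ and a small constant, all non-adaptive,
one-sided testers make $\Omega(\eps^{-2}\sqrt d\log d)$ queries. In this range the one-sided
non-adaptive complexity is thus determined up to a constant factor. The analysis of the tester is
self-contained, and uses no directed Talagrand inequality.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

The hypergrid $[n]^d$ is ordered coordinatewise: $x\preceq y$ means that $x_i\le y_i$ for every $i$.
A \emph{violation} of a function $f:[n]^d\to\{0,1\}$ is a pair $x\prec y$ with $f(x)>f(y)$, and $f$ is
\emph{monotone} if it has none. We write $\eps_f$ for the least fraction of values that must be changed
to make $f$ monotone, and call $f$ \emph{$\eps$-far} if $\eps_f\ge\eps$. A \emph{monotonicity tester}
queries $f$ and must tell monotone functions from $\eps$-far ones, with error probability at most $1/3$.
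It is \emph{one-sided} if it never rejects a monotone function, and \emph{non-adaptive} if all its queries
are fixed in advance. The problem goes back to~\cite{GGLRS00,DGLRRS99}; its history is reviewed in
\S\ref{sec:related}. Throughout, $d\ge2$ and $\eps\in(0,1)$.

On the hypercube ($n=2$), Khot, Minzer, and Safra~\cite{KMS18} designed a non-adaptive, one-sided tester
with $\otilde(\eps^{-2}\sqrt d)$ queries, and $\Omega(\sqrt d)$ queries are necessary for such
testers~\cite{FLNRRS02}. For arbitrary $n$, Black, Chakrabarty, and Seshadhri~\cite{BCS23b} obtained
$\eps^{-2}d^{1/2+O(1/\log\log d)}$ queries. They asked two questions. Can the $d^{o(1)}$ overhead be made
polylogarithmic? And are hypergrids harder than hypercubes, perhaps by a factor of $\log d$?
Our first theorem answers the first question, with a single logarithm. To our knowledge, this bound is new for
the hypercube as well.

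\begin{graybox}
\begin{theorem}\label{thm:grid}
For every $n$, monotonicity of functions $f:[n]^d\to\{0,1\}$ has a non-adaptive, one-sided tester that makes
$O(\eps^{-2}\sqrt d\log d)$ queries.
\end{theorem}
\end{graybox}

Nothing is special about the uniform measure. Given a product probability measure $\mu=\prod_i\mu_i$ on $\RR^d$,
define the distance of $f$ to monotonicity as the infimum of $\mu(f\ne g)$ over measurable monotone
$g:\RR^d\to\{0,1\}$.

\begin{graybox}
\begin{theorem}\label{thm:product}
For every product probability measure $\mu$ on $\RR^d$, monotonicity of measurable functions
$f:\RR^d\to\{0,1\}$ has a non-adaptive, one-sided tester that makes $O(\eps^{-2}\sqrt d\log d)$ queries.
\end{theorem}
\end{graybox}

We complement these results with a matching lower bound.

\begin{graybox}
\begin{theorem}\label{thm:lower}
There is a constant $\eps_0>0$ such that the following holds for every fixed $\gamma\in(0,1/2)$ and all
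sufficiently large $d$. If $n\ge2$ and $d^{-1/2+\gamma}\le\eps\le\eps_0$, then every non-adaptive, one-sided
monotonicity tester for $f:[n]^d\to\{0,1\}$ makes $\Omega_\gamma(\eps^{-2}\sqrt d\log d)$ queries.
\end{theorem}
\end{graybox}

For one-sided testers and $\eps$ in this range, the second question therefore has a negative answer.
Up to a constant factor, the non-adaptive complexity is the same for all $n\ge2$.

\subsection{Algorithm Description}\label{sec:alg}

The tester compares two points of a directed random walk. We define it on the solid cube $\UU:=[0,1)^d$ with
Lebesgue measure. Hypergrids and product measures are reduced to this case in \S\ref{sec:proofs}.
For $x,y\in\UU$, define $x\oplus y\in\UU$ by
\[
(x\oplus y)_i:=x_i+(1-x_i)\,y_i=1-(1-x_i)(1-y_i).
\]
This operation is commutative and associative, and $x\oplus y\succeq x$.

\begin{definition}[Harmonic Walk]\label{def:walk}
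Let $\eta\in(0,1)$ and $H:=\ln(1/\eta)$. A \emph{step} is a random vector $\xi=\beta e_i$, where $i$ is uniform
in $[d]$ and, independently, $\beta\in(\eta,1)$ has density $1/(H\beta)$. The \emph{harmonic walk} from $X_0$ is
the sequence $X_t:=X_{t-1}\oplus\xi_t$, where $\xi_1,\xi_2,\ldots$ are independent steps.
\end{definition}

In words, each step picks a coordinate and covers a $\beta$ fraction of the remaining distance to $1$.
The multi-scale choice of $\beta$ is a continuous relative of the dyadic jumps in~\cite{BCS18,BCS23b}.
The feature we add is that steps commute exactly, even when they act on the same coordinate.

\begin{algorithm}[ht]
\caption{Monotonicity tester for Boolean functions on $\UU$}\label{alg:main}
\textbf{Input:} $f:\UU\to\{0,1\}$ and $\eps\in(0,1)$.
\begin{enumerate}[noitemsep]
\item Set $\eta:=\eps/(400d)$, $H:=\ln(1/\eta)$, and $T:=\lceil \eps H\sqrt d/64\rceil$.
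\item Choose $s\in\{0,\ldots,2T-1\}$ uniformly. Choose $\ell\in\{1,\ldots,2T\}$ with probability
proportional to $1/\ell$.
\item Choose $X_0\in\UU$ uniformly, and run the harmonic walk for $s+\ell$ steps.
\item Query $f(X_s)$ and $f(X_{s+\ell})$. Reject if $f(X_s)>f(X_{s+\ell})$.
\end{enumerate}
\end{algorithm}

Algorithm~\ref{alg:main} never rejects a monotone function. The bulk of the paper establishes its soundness.

\begin{graybox}
\begin{theorem}[Main Theorem]\label{thm:main}
If a Borel function $f:\UU\to\{0,1\}$ is $\eps$-far from monotone, then Algorithm~\ref{alg:main} rejects with
probability $\Omega\big(\eps^2/(\sqrt d\log d)\big)$.
\end{theorem}
\end{graybox}

\subsection{Analysis Overview}\label{sec:overview}

This subsection is informal. The analyses in~\cite{KMS18,BCS23a,BCS23b} start from a robust directed Talagrand
inequality, extract a nearly regular graph of violated edges, and argue that the walk crosses one of these edges.
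The $d^{o(1)}$ loss in~\cite{BCS23b} is the price of regularity. We do not construct such a graph.
Instead, we estimate a single quadratic quantity from both sides.

\paragraph{Smoothing and energy.}
Let $F(x)$ be the average value of $f$ over the first $T$ points of a walk from $x$. Each step moves the uniform
distribution by at most $1/(H\sqrt d)$ in total variation, so $T$ steps move it by a small multiple of $\eps$.
Hence either the walk already sees many violations, or $F$ is close to $f$. In the latter case $F$ is also far from
monotone. We study the \emph{directed energy} $\cE(F)$, the mean square of the amount by which $F$ drops in one step.

\paragraph{Far from monotone implies large energy.}
A directed $L^2$ Poincar\'e inequality gives $\cE(F)\gtrsim\eps/(dH)$. On a line, this follows from the structure of
isotonic regression. It extends to $d$ dimensions with no loss, because the residuals of the regressions in
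different directions have nonnegative inner products.

\paragraph{Large energy implies many inversions.}
Write down the values of $f$ along the walk, and let $m$ be the expected number of disjoint inversions
(a $1$ followed later by a $0$) in this string. Our central lemma is the reverse inequality $\cE(F)\lesssim m/T^2$.
Together, the two bounds give $m/T\gtrsim \eps T/(dH)\gtrsim\eps^2/\sqrt d$. The factor $H$ cancels, so the jump
scales cost nothing. What remains is to find an inversion in a one-dimensional string, and this costs the factor
$\log T=O(\log d)$.

To prove the reverse inequality, we bound the correlation between a nonnegative weight on the last step and the drop
in $f$ at that step. If the current value is $0$, there can be no drop. If we have known for $k$ steps that the
value ought to be $1$, then commutativity lets us replace the last step by the average of the last $k$ steps.
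This average is well concentrated, and it matters only when the value turns out to be $0$, which we charge to an
inversion. The difficulty is that the string may switch between these two regimes many times. We therefore discard
the \emph{fleeting} ones, which are likely to be cancelled by a later zero and can be paid for directly.
After that, the expected number of switches is constant.

\paragraph{Why a logarithm is necessary.}
Take a halfspace in which most weights are $1$ and a few random weights are $-\Delta$. Its violations are best
detected by pairs at distance about $\Delta$, and there are $\Omega(\log d)$ possible scales for $\Delta$.
A general tester could try to reuse its queries across scales. We rule this out by building one spanning forest of
the query set, scale by scale. Each forest edge is useful essentially only at its own scale.

\paragraph{Road map.}
Section~\ref{sec:prelim} collects three elementary facts. Section~\ref{sec:energy} states the two energy
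inequalities, and Section~\ref{sec:analysis} derives Theorem~\ref{thm:main} from them. They are proved in
Sections~\ref{sec:poincare} and~\ref{sec:reverse}. Section~\ref{sec:proofs} deduces Theorems~\ref{thm:grid}
and~\ref{thm:product}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\subsection{Related Work}\label{sec:related}

On the hypercube, the $O(d/\eps)$ edge tester of~\cite{GGLRS00} was first beaten by Chakrabarty and
Seshadhri~\cite{CS16}, who introduced the approach of path testers and directed isoperimetry. Their bound was improved
in~\cite{CST14}, and then to $\otilde(\eps^{-2}\sqrt d)$ in~\cite{KMS18}.
On hypergrids, testers with $\otilde(d/\eps)$ queries appear in~\cite{DGLRRS99,BRY14}, and testers with
$\otilde_\eps(d^{5/6})$ queries in~\cite{BCS18,BCS20}. The exponent $1/2$ was reached, with a polynomial dependence on
$n$, by Braverman, Khot, Kindler, and Minzer~\cite{BKKM23} and by Black, Chakrabarty, and Seshadhri~\cite{BCS23a}.
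The former paper also treats biased hypercubes. The closest result to ours is~\cite{BCS23b}. Applying the same shift
to both ends of an edge is a key idea there, and it is implicit here in the differences $F(x)-F(x\oplus\xi)$.
Our observation that short walks rarely change the value of $f$ is a form of the persistence argument of~\cite{KMS18}.

Directed $L^2$ Poincar\'e inequalities were proved by Ferreira Pinto Jr.~\cite{Fer24} for the solid cube with the
usual gradient, and by Fei and Ferreira Pinto Jr.~\cite{FF25} for the hypercube. Both papers study a directed heat flow.
Our Lemma~\ref{lem:tensor} extends the inequality of~\cite{FF25} from $[2]^d$ to $[N]^d$, and its proof is a
variational version of their approach. Pairing a Poincar\'e inequality with a reverse inequality for a smoothed
function is a classical technique in the undirected setting; see Ledoux~\cite{Led94}. The directed reverse inequality
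(Lemma~\ref{lem:reverse}) is, as far as we know, new.

For lower bounds, Fischer et al.~\cite{FLNRRS02} proved $\Omega(\sqrt d)$ for one-sided non-adaptive testers by a
spanning forest argument, which we refine. The dependence of such bounds on $\eps$ is studied in~\cite{BCGM12,KMS18};
the contribution of Theorem~\ref{thm:lower} is the additional logarithm. Random halfspaces with some negative weights
were used as hard instances in~\cite{CST14,CDST15}. With two-sided error, the known bounds are
$\widetilde\Omega(\sqrt d)$ for non-adaptive testers~\cite{CWX17}, and $\Omega(d^{1/2-c})$, for every constant $c>0$,
for adaptive testers~\cite{CCCPS25}.

\subsection{Discussion}

Theorem~\ref{thm:lower} uses both one-sidedness and non-adaptivity. We do not know whether dropping either restriction
allows $O_\eps(\sqrt d)$ queries. We also do not determine the complexity when $\eps\le d^{-1/2+o(1)}$. Finally,
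\cite{BCS23a} proposed reaching $\otilde(\eps^{-2}\sqrt d)$ through a conjectured weighted isoperimetric inequality.
Our proof bypasses that conjecture and does not settle it.

\section{Technical Preliminaries}\label{sec:prelim}

We write $a_+:=\max(a,0)$, and $x^{i\to z}$ for the point $x$ with its $i$th coordinate replaced by $z$.
All functions on $\UU$ are Borel. Given $f$ and a harmonic walk, we always write
\[
h_t:=f(X_t).
\]
The proofs of the three claims in this section are in Appendix~\ref{sec:deferred}.

\subsection{Inversions}

\begin{definition}
An \emph{inversion} of a binary string $h=(h_0,\ldots,h_L)$ is a pair $s<t$ with $h_s=1$ and $h_t=0$.
We let $M(h)$ be the largest number of inversions with pairwise distinct endpoints.
\end{definition}

The following is a version of the usual midpoint argument for testing on a line~\cite{DGLRRS99}.

\begin{claim}\label{clm:line}
For every binary string $h$, $\ M(h)\le 2\sum_{s<t}h_s(1-h_t)/(t-s)$.
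\end{claim}

\subsection{The Drift of the Walk}

\begin{claim}\label{clm:drift}
If $X_0$ is uniform in $\UU$, then the law of $X_t$ is within total variation distance $t/(H\sqrt d)$ of uniform.
\end{claim}

\subsection{A Tail Bound for Averages}

The next claim combines the Kac--Spitzer formula~\cite{Kac54,Spi56} with Kingman's inequality~\cite{Kin62}.

\begin{claim}\label{clm:tail}
Let $y_1,y_2,\ldots$ be i.i.d.\ with mean $0$ and variance at most $1$, and let $\lambda>0$. Then
\[
\sum_{k\ge1}\EX\Big(\Big|\frac{y_1+\cdots+y_k}{k}\Big|-\lambda\Big)_+\le\frac1\lambda .
\]
\end{claim}

\section{Directed Energy and the Smoothed Function}\label{sec:energy}

\begin{definition}[Directed Energy]\label{def:energy}
For $F:\UU\to[0,1]$, a uniform point $x$ and a step $\xi$, let
\[
\cE(F):=\EX_{x,\xi}\big(F(x)-F(x\oplus\xi)\big)_+^2 .
\]
\end{definition}

The substitution $z=x_i+(1-x_i)\beta$ turns $d\beta/\beta$ into $dz/(z-x_i)$. Therefore
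\begin{equation}\label{eq:energy}
dH\cdot\cE(F)=\sum_{i=1}^d\int_{\UU}\int_{x_i+\eta(1-x_i)}^1
\frac{\big(F(x)-F(x^{i\to z})\big)_+^2}{z-x_i}\,dz\,dx .
\end{equation}

\begin{definition}[Smoothed Function]\label{def:smooth}
For $f:\UU\to\{0,1\}$, let $P^tf(x):=\EX[h_t\mid X_0=x]$. The \emph{$T$-smoothing} of $f$ is
$F_T:=\frac1T\sum_{t=0}^{T-1}P^tf$.
\end{definition}

The analysis rests on two lemmas. The first bounds the energy from below, and is proved in \S\ref{sec:poincare}.

\begin{lemma}[Directed Poincar\'e Lemma]\label{lem:poincare}
For every $F:\UU\to[0,1]$,
\[
\inf_{G}\ \|F-G\|_2^2\ \le\ 8dH\cdot\cE(F)+12d\eta,
\]
where $G$ ranges over monotone functions $\UU\to\RR$.
\end{lemma}

The second bounds the energy from above, and is proved in \S\ref{sec:reverse}.

\begin{lemma}[Reverse Poincar\'e Lemma]\label{lem:reverse}
For every $f:\UU\to\{0,1\}$, every $T\ge1$, and every $x\in\UU$,
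\[
\EX_\xi\big(F_T(x)-F_T(x\oplus\xi)\big)_+^2\ \le\ \frac{324}{T^2}\cdot\EX\big[M(h_0,\ldots,h_T)\mid X_0=x\big].
\]
\end{lemma}

\section{Tester Analysis}\label{sec:analysis}

In this section $\eta,H,T$ are as in Algorithm~\ref{alg:main}, the point $X_0$ is uniform, and
\[
m:=\EX\,M(h_0,\ldots,h_{2T}).
\]

\subsection{Random Chains Have Many Inversions}

\begin{claim}\label{clm:close}
$\displaystyle\|f-F_T\|_2^2\le\frac{2m}{T}+\frac{2(T-1)}{H\sqrt d}$.
\end{claim}

\begin{proof}
Put $\kappa:=1/(H\sqrt d)$. Since $|f-F_T|\le1$, we have
$\|f-F_T\|_2^2\le\|f-F_T\|_1\le\frac1T\sum_{t<T}\Pr[h_0\ne h_t]$.
Fix $1\le t<T$. The pair $(h_s,h_{s+t})$ is generated from $X_s$ exactly as $(h_0,h_t)$ is generated from $X_0$.
So Claim~\ref{clm:drift} gives
\[
\Pr[h_0>h_t]\le\Pr[h_s>h_{s+t}]+s\kappa .
\]
Inversions of the same length $t$ have distinct endpoints, since a $1$ can only be a left endpoint and a $0$ only a
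right endpoint. Averaging over $0\le s<T$ thus yields $\Pr[h_0>h_t]\le m/T+(T-1)\kappa/2$.
Using Claim~\ref{clm:drift} once more,
\[
\Pr[h_0\ne h_t]=2\Pr[h_0>h_t]+\EX[h_t-h_0]\le 2m/T+2(T-1)\kappa.\qedhere
\]
\end{proof}

\begin{lemma}[Chain Lemma]\label{lem:chain}
Every $f:\UU\to\{0,1\}$ satisfies $\displaystyle\ \eps_f\le\frac\eps2+21000\cdot\frac{dH}{T}\cdot\frac mT$.
\end{lemma}

\begin{proof}
If $G:\UU\to\RR$ is monotone, so is $g:=\one[G\ge1/2]$, and $\one[f\ne g]\le4(f-G)^2$ pointwise. Hence
\[
\eps_f\le4\inf_G\|f-G\|_2^2\le8\|f-F_T\|_2^2+8\inf_G\|F_T-G\|_2^2 .
\]
Averaging Lemma~\ref{lem:reverse} over $x$ gives $\cE(F_T)\le324m/T^2$. By Claim~\ref{clm:close} and
Lemma~\ref{lem:poincare},
\[
\eps_f\le\frac{16(T-1)}{H\sqrt d}+96d\eta+\frac{16m}{T}+\frac{64\cdot324\,dH\,m}{T^2}.
\]
The choices of $T$ and $\eta$ make each of the first two terms at most $\eps/4$. Since $H>5$, we have
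$T\le1+dH/64\le dH$. So the last two terms add up to at most $21000\,dHm/T^2$.
\end{proof}

\subsection{Putting the Pieces Together: Proof of Theorem~\ref{thm:main}}

The algorithm picks each pair of times $0\le s<t\le2T$ with probability at least
$\big(2T(1+\ln 2T)(t-s)\big)^{-1}$. By Claim~\ref{clm:line},
\begin{equation}\label{eq:reject}
\Pr[\text{reject}]\ \ge\ \frac{m}{4T(1+\ln2T)} .
\end{equation}
If $\eps_f\ge\eps$, then Lemma~\ref{lem:chain} gives $m/T\ge\eps T/(42000\,dH)$. Since $T\ge\eps H\sqrt d/64$, this is
$\Omega(\eps^2/\sqrt d)$. Finally, $\eps H=\eps\ln(400d)+\eps\ln(1/\eps)=O(\log d)$. So $T=O(\sqrt d\log d)$, and
$1+\ln2T=O(\log d)$. \qed

\begin{remark}
As $T/(1+\ln 2T)=\Omega(1)$, the rejection probability is also $\Omega(\eps/(dH))$. So for very small $\eps$, the same
algorithm recovers the $O(\frac d\eps\log\frac d\eps)$ query bound of~\cite{BRY14}.
\end{remark}

\section{Proof of the Directed Poincar\'e Lemma, Lemma~\ref{lem:poincare}}\label{sec:poincare}

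We prove the inequality on a finite line, then on a finite grid, and then pass to the limit. For finite domains we use
the unnormalized Euclidean norm. Recall two facts about the projection $\Pi$ onto a closed convex set $K$.
It is $1$-Lipschitz, and $\ip{u-\Pi u}{w-\Pi u}\le0$ for all $w\in K$.

\subsection{One Dimension}

Let $\Pi$ be the projection of $\RR^N$ onto the nondecreasing sequences.

\begin{claim}\label{clm:oned}
Let $u:[N]\to[0,1]$, and let $k\ge1$ be an integer. Then
\[
\|u-\Pi u\|^2\le8D(u)+12k,\qquad\text{where}\quad D(u):=\sum_{x,z:\ z\ge x+k}\frac{(u(x)-u(z))_+^2}{z-x+1}.
\]
\end{claim}

\begin{proof}
Let $v:=\Pi u$. Its values lie in $[0,1]$, since truncating to $[0,1]$ preserves monotonicity and can only bring $v$
closer to $u$. Fix $x\le N-2k$. Let $e$ be the largest index with $v(e)=v(x+2k)$, and let $I:=\{x+k,\ldots,e\}$.
For small $\theta>0$, the sequence $v+\theta\one_I$ is nondecreasing. Hence $\ip{u-v}{\one_I}\le0$, and the average of
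$u$ on $I$ is at most $v(x+2k)$. It follows that
\[
u(x)-v(x)\le\frac1{|I|}\sum_{z\in I}\big(u(x)-u(z)\big)+\big(v(x+2k)-v(x)\big).
\]
Since $|I|>k$, each $z\in I$ satisfies $z-x+1\le|I|+k\le2|I|$. By Jensen's inequality and
$0\le v(x+2k)-v(x)\le1$,
\[
(u(x)-v(x))_+^2\le4\sum_{z\ge x+k}\frac{(u(x)-u(z))_+^2}{z-x+1}+2\big(v(x+2k)-v(x)\big).
\]
Sum over $x\le N-2k$. The last terms telescope to at most $4k$, and the remaining values of $x$ contribute at most
$2k$. So $\sum_x(u(x)-v(x))_+^2\le4D(u)+6k$.

The reflection $u(x)\mapsto1-u(N+1-x)$ preserves $D$ and commutes with $\Pi$. Applying the same bound to the reflected
sequence gives $\sum_x(v(x)-u(x))_+^2\le4D(u)+6k$.
\end{proof}

We also need the standard fact that $\Pi$ preserves order.

\begin{claim}\label{clm:order}
If $u\le u'$ pointwise, then $\Pi u\le\Pi u'$ pointwise.
\end{claim}

\begin{proof}
Let $v=\Pi u$, $v'=\Pi u'$, and $w=(v-v')_+$. Both $v-w=\min(v,v')$ and $v'+w=\max(v,v')$ are nondecreasing.
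So $\ip{u-v}{w}\ge0\ge\ip{u'-v'}{w}$. This gives $\|w\|^2=\ip{v-v'}{w}\le\ip{u-u'}{w}\le0$.
\end{proof}

\subsection{Tensorization}

Let $K_i$ be the cone of functions $[N]^d\to\RR$ that are nondecreasing in coordinate $i$. The monotone functions form
the cone $K=\bigcap_iK_i$. The projection $\Pi_i$ onto $K_i$ applies $\Pi$ separately to every line in direction $i$.
By Claim~\ref{clm:order}, $\Pi_j$ maps $K_i$ into $K_i$ for all $i,j$.

\begin{lemma}\label{lem:tensor}
Every $F:[N]^d\to\RR$ satisfies $\dist(F,K)^2\le\sum_{i=1}^d\dist(F,K_i)^2$.
\end{lemma}

\begin{proof}
Consider any $G:[N]^d\to\RR$, and let $r_i:=G-\Pi_iG$. Since $\Pi_j\Pi_iG\in K_i$, we have
$\ip{r_i}{\Pi_j\Pi_iG-\Pi_iG}\le0$. Therefore
\[
\|r_i\|^2\le\ip{r_i}{G-\Pi_j\Pi_iG}=\ip{r_i}{r_j}+\ip{r_i}{\Pi_jG-\Pi_j\Pi_iG}\le\ip{r_i}{r_j}+\|r_i\|^2,
\]
where the last step uses that $\Pi_j$ is $1$-Lipschitz. So $\ip{r_i}{r_j}\ge0$ for all $i,j$.

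Let $\Phi(G):=(\sum_i\|r_i\|^2)^{1/2}$ and $w:=\sum_ir_i$. We have just shown that $\|w\|\ge\Phi(G)$. Moreover,
\[
\Phi(G-\theta w)^2\le\sum_i\|r_i-\theta w\|^2=\Phi(G)^2-2\theta\|w\|^2+d\theta^2\|w\|^2 .
\]
Thus if $\Phi(G)>0$, then $\Phi(G-\theta w)\le\Phi(G)-\theta\|w\|+O(\theta^2)$ as $\theta\downarrow0$.

Now fix $c\in(0,1)$, and let $G$ minimize the continuous, coercive function $\Phi(G)+c\|G-F\|$. If $\Phi(G)>0$, then
moving to $G-\theta w$ for small $\theta>0$ lowers this objective, which is impossible. So $G\in K$. Comparing with the
objective at $F$ gives $c\|G-F\|\le\Phi(F)$. Let $c\to1$.
\end{proof}

\subsection{Passing to the Solid Cube}

Let $F:\UU\to[0,1]$. Cut $\UU$ into $N^d$ equal half-open cells, and let $\bar F:[N]^d\to[0,1]$ record the average of
$F$ on each cell. Set $k:=\lceil\eta N\rceil+1$. Lemma~\ref{lem:tensor}, with Claim~\ref{clm:oned} applied to each line,
gives a monotone $G:[N]^d\to\RR$ such that
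\begin{equation}\label{eq:grid}
\frac{\|\bar F-G\|^2}{N^d}\le\frac{8}{N^d}\sum_{i=1}^d\sum_{b\in[N]^d}\ \sum_{c=b_i+k}^N
\frac{\big(\bar F(b)-\bar F(b^{i\to c})\big)_+^2}{c-b_i+1}+\frac{12dk}{N}.
\end{equation}
Fix a term $(i,b,c)$. Let $x$ range over cell $b$, and $z$ over $[\frac{c-1}N,\frac cN)$. Then
$\eta\le z-x_i\le(c-b_i+1)/N$. The difference $\bar F(b)-\bar F(b^{i\to c})$ is the average of $F(x)-F(x^{i\to z})$ over
this region, which has volume $N^{-d-1}$. By Jensen's inequality,
\[
\frac1{N^d}\cdot\frac{\big(\bar F(b)-\bar F(b^{i\to c})\big)_+^2}{c-b_i+1}
\le\iint\frac{\big(F(x)-F(x^{i\to z})\big)_+^2}{z-x_i}\,dz\,dx .
\]
For each $i$, these regions are disjoint and lie in the domain of integration of~\eqref{eq:energy}. So the right side
of~\eqref{eq:grid} is at most $8dH\cE(F)+12dk/N$. View $\bar F$ and $G$ as step functions on $\UU$. As $N\to\infty$, we
have $\bar F\to F$ in $L^2$ and $k/N\to\eta$. This proves Lemma~\ref{lem:poincare}. \qed

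\section{Proof of the Reverse Poincar\'e Lemma, Lemma~\ref{lem:reverse}}\label{sec:reverse}

Throughout this section the starting point $X_0=x$ is fixed. We write $h=(h_0,\ldots,h_T)$ and $m_x:=\EX\,M(h)$, and let
$\cF_t$ be the $\sigma$-algebra generated by $\xi_1,\ldots,\xi_t$. We will prove the following dual statement.

\begin{lemma}\label{lem:cov}
Let $a$ be a bounded nonnegative function on steps, and let $\|a\|^2:=\EX\,a(\xi)^2$. Then
\[
\EX\sum_{t=1}^T(h_{t-1}-h_t)\,a(\xi_t)\ \le\ 18\,\|a\|\sqrt{m_x}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:reverse}, given Lemma~\ref{lem:cov}]
Because steps commute,
\[
\EX[h_{t-1}-h_t\mid\xi_t=\xi]=P^{t-1}f(x)-P^{t-1}f(x\oplus\xi).
\]
So the left side of Lemma~\ref{lem:cov} equals $T\cdot\EX_\xi\big[a(\xi)(F_T(x)-F_T(x\oplus\xi))\big]$.
Choose $a(\xi):=(F_T(x)-F_T(x\oplus\xi))_+$. Then $T\|a\|^2\le18\|a\|\sqrt{m_x}$, so $\|a\|^2\le324m_x/T^2$.
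\end{proof}

We turn to Lemma~\ref{lem:cov}. By scaling, assume $\|a\|=1$. Put $\bar a:=\EX\,a(\xi)\in[0,1]$ and
$y_t:=a(\xi_t)-\bar a$. The $y_t$ are i.i.d., with mean $0$ and variance at most $1$. Fix $\lambda>0$, and define
\[
\psi(k):=\EX\Big(\Big|\frac{y_1+\cdots+y_k}{k}\Big|-\lambda\Big)_+,
\qquad\text{so that}\qquad\sum_{k\ge1}\psi(k)\le\frac1\lambda
\]
by Claim~\ref{clm:tail}. Since $1\le\lambda+1/(4\lambda)$, we also have
\begin{equation}\label{eq:amgm}
\bar a\,W\le\lambda W+\frac1{4\lambda}\qquad\text{for }W\in\{0,1\}.
\end{equation}

\begin{claim}[Exchange]\label{clm:exchange}
Let $0\le r<t\le T$, let $A\in\cF_r$, and let $W$ be a $\{0,1\}$-valued function of $X_t$. Then
\[
\big|\EX[\one_AWy_t]\big|\le\lambda\,\EX[\one_AW]+\Pr[A]\,\psi(t-r).
\]
\end{claim}

\begin{proof}
Permuting $\xi_{r+1},\ldots,\xi_t$ changes neither $\one_A$ nor $X_t$. So $\EX[\one_AWy_t]=\EX[\one_AW\bar y]$, where
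$\bar y$ is the average of $y_{r+1},\ldots,y_t$. Now use $W|\bar y|\le\lambda W+(|\bar y|-\lambda)_+$ and the independence
of $\bar y$ and $A$.
\end{proof}

\subsection{Durable and Fleeting Ones}

Read $h$ as a string of brackets, with $1$ opening and $0$ closing. If $h_s=1$, its \emph{partner} $\rho(s)$ is the least
$r\in(s,T]$ such that $h_s,\ldots,h_r$ contains equally many zeros and ones. If there is no such $r$, set
$\rho(s)=\infty$. Call $s$ \emph{matched} if $h_s=1$ and $\rho(s)<\infty$. We use three basic properties of bracket
matching.
\begin{enumerate}[label=(P\arabic*),noitemsep]
\item The pairs $(s,\rho(s))$ with $s$ matched are inversions with distinct endpoints. So at most $M(h)$ positions are
matched.
\item If $s$ is matched, then $[s,\rho(s))$ contains exactly $(\rho(s)-s+1)/2$ ones, and all are matched.
\item If $h_s=1$ and $\rho(s)=\infty$, then every zero after $s$ is the partner of a one after $s$.
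\end{enumerate}

\begin{definition}
Time $s$ is \emph{durable} if $h_s=1$ and $\Pr[\rho(s)=\infty\mid\cF_s]\ge1/2$. It is \emph{fleeting} if $h_s=1$ and it
is not durable. Let $g_s$ and $b_s$ be the indicators of these two events, so that $h_s=g_s+b_s$.
\end{definition}

The partner of $s$ depends only on $h_s,\ldots,h_T$. By the Markov property, $g_s$ and $b_s$ are therefore functions of
$X_s$ for each fixed $s$, and Claim~\ref{clm:exchange} applies to them. Also, $b_s\le2\Pr[s\text{ is matched}\mid\cF_s]$.
So (P1) gives
\begin{equation}\label{eq:fleeting}
\EX\sum_{s=0}^Tb_s\le2m_x .
\end{equation}

\begin{claim}\label{clm:b}
$\displaystyle\EX\sum_{t=1}^T(b_{t-1}-b_t)\,a(\xi_t)\le2\lambda m_x+\frac5{4\lambda}$.
\end{claim}

\begin{proof}
Substitute $a(\xi_t)=\bar a+y_t$, and note that $\EX[b_{t-1}y_t]=0$. The left side becomes
$\bar a\,\EX[b_0-b_T]-\sum_{t=1}^T\EX[b_ty_t]$. By~\eqref{eq:amgm}, and Claim~\ref{clm:exchange} with $r=0$, this is at
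most
\[
\lambda\,\EX b_0+\frac1{4\lambda}+\sum_{t=1}^T\big(\lambda\,\EX b_t+\psi(t)\big).
\]
Now apply~\eqref{eq:fleeting} and $\sum_t\psi(t)\le1/\lambda$.
\end{proof}

\subsection{Phases}

Set $\tau_0:=0$. For $j=1,2,\ldots$, let $\sigma_j$ be the first durable time in $[\tau_{j-1},T)$, and stop if there is
none. Otherwise, \emph{phase} $j$ starts at $\sigma_j$ and ends at
\[
\tau_j:=\min\big\{T,\ \sigma_j+2(\rho(\sigma_j)-\sigma_j)\big\}.
\]
Note that $\tau_j>\sigma_j$. The phase \emph{covers} the steps $t$ with $\sigma_j<t\le\tau_j$. It runs for twice as long
as it takes to find the partner of $\sigma_j$, so we will know well in advance whether a step is covered.

For $s<T$, the values $h_0,\ldots,h_s$ and $g_0,\ldots,g_s$ determine which phases have started and ended by time $s$.
In particular, $\{\sigma_j=s\}\in\cF_s$. Let $N$ be the number of phases, and let $Z$ be the number of covered steps $t$
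with $g_t=0$.

\begin{claim}\label{clm:phases}
$\EX N\le2$ and $\EX Z\le6m_x$.
\end{claim}

\begin{proof}
Phases start at durable times. So given that phase $j$ exists, with probability at least $1/2$ we have
$\rho(\sigma_j)=\infty$, and then it is the last phase. Hence $\EX N\le2$.

Let $u_j$ be the number of matched positions in $[\sigma_j,\tau_j)$. These intervals are disjoint, so
$\sum_ju_j\le M(h)$ by (P1). If $\rho(\sigma_j)<\infty$, then $\rho(\sigma_j)\le\tau_j$, and by (P2) phase $j$ covers at
most $2(\rho(\sigma_j)-\sigma_j)\le4u_j$ steps in total. If $\rho(\sigma_j)=\infty$, then $\tau_j=T$, and by (P3) the phase
covers at most $u_j$ steps with $h_t=0$. Thus at most $4M(h)$ covered steps have $h_t=0$. Any other step counted by $Z$
has $b_t=1$. By~\eqref{eq:fleeting}, $\EX Z\le4m_x+2m_x$.
\end{proof}

\begin{claim}\label{clm:g}
$\displaystyle\EX\sum_{t=1}^T(g_{t-1}-g_t)\,a(\xi_t)\le12\lambda m_x+\frac9{2\lambda}$.
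\end{claim}

\begin{proof}
If step $t$ is not covered, then $g_{t-1}=0$, since otherwise a phase would start at $t-1$. As $a\ge0$, such a step
contributes at most $0$. Within each phase, substitute $a(\xi_t)=\bar a+y_t$ and telescope, using $g_{\sigma_j}=1$:
\begin{equation}\label{eq:split}
\sum_{t=1}^T(g_{t-1}-g_t)\,a(\xi_t)\le\sum_{j=1}^N\bar a\,(1-g_{\tau_j})+\sum_{t\text{ covered}}(g_{t-1}-g_t)\,y_t .
\end{equation}
The $\tau_j$ are distinct covered steps. By~\eqref{eq:amgm}, the first sum on the right is at most
$\lambda Z+N/(4\lambda)$.

For the second sum, let $s\ge0$ and $k\ge1$ with $t:=s+k\le T$. Let $A_{s,k}$ be the event that a phase starts at $s$
and covers $t$. Equivalently, a phase starts at $s$ and $\rho(s)>r$, where $r:=s+\lceil k/2\rceil-1$. So
$A_{s,k}\in\cF_r$, and $t-r=\lfloor k/2\rfloor+1$. The variable $\one_{A_{s,k}}(g_{t-1}-1)$ is $\cF_{t-1}$-measurable,
and hence uncorrelated with $y_t$. By Claim~\ref{clm:exchange},
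\begin{align*}
\EX\big[\one_{A_{s,k}}(g_{t-1}-g_t)y_t\big]&=\EX\big[\one_{A_{s,k}}(1-g_t)y_t\big]\\
&\le\lambda\,\EX\big[\one_{A_{s,k}}(1-g_t)\big]+\Pr[\text{a phase starts at }s]\cdot\psi(\lfloor k/2\rfloor+1).
\end{align*}
Sum over $s$ and $k$. Each covered step is counted exactly once, and each value of $\lfloor k/2\rfloor+1$ arises from at
most two values of $k$. So the second sum in~\eqref{eq:split} has expectation at most $\lambda\EX Z+2\,\EX N/\lambda$.
The total is at most $2\lambda\EX Z+9\,\EX N/(4\lambda)$, and Claim~\ref{clm:phases} finishes the proof.
\end{proof}

Adding Claims~\ref{clm:b} and~\ref{clm:g} bounds the left side of Lemma~\ref{lem:cov} by
$14\lambda m_x+23/(4\lambda)$, for every $\lambda>0$. The infimum over $\lambda$ is $\sqrt{322m_x}\le18\sqrt{m_x}$.
This proves Lemma~\ref{lem:cov}. \qed

\section{Proof of Theorem~\ref{thm:grid} and Theorem~\ref{thm:product}}\label{sec:proofs}

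We use the monotone embedding argument of~\cite{BKKM23}. Let $\mu=\prod_i\mu_i$ and let $f$ be Borel.
Theorem~\ref{thm:grid} is the case where each $\mu_i$ is uniform on $[n]$. For $u\in(0,1)^d$, define the quantile map
$\phi(u)_i:=\inf\{y:\mu_i((-\infty,y])\ge u_i\}$. It is monotone, and on the hypergrid it is
$\phi(u)_i=\lceil nu_i\rceil$. Let $\tilde f:=f\circ\phi$ on $(0,1)^d$, and let $\tilde f:=0$ on the rest of $\UU$.
A query to $\tilde f$ costs at most one query to $f$, and $\tilde f$ is monotone whenever $f$ is.

Suppose $f$ is $\eps$-far with respect to $\mu$, and let $g:\UU\to\{0,1\}$ be monotone. Extend $g$ by the value $1$ to the
rest of $[0,1]^d$. For $v\in[0,1]^d$, define the monotone map
\[
\Psi_v(y)_i:=\mu_i((-\infty,y_i))+v_i\,\mu_i(\{y_i\}).
\]
This is the distributional transform~\cite{Rus09}: if $y\sim\mu$ and $v$ is uniform and independent of $y$, then
$\Psi_v(y)$ is uniform and $\phi(\Psi_v(y))=y$ almost surely. Each $g\circ\Psi_v$ is monotone, so
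\[
\Pr_{u}[\tilde f(u)\ne g(u)]=\EX_v\,\mu\big(f\ne g\circ\Psi_v\big)\ge\eps .
\]
Thus $\tilde f$ is $\eps$-far. By Theorem~\ref{thm:main}, $O(\eps^{-2}\sqrt d\log d)$ independent runs of
Algorithm~\ref{alg:main} on $\tilde f$ reject with probability at least $2/3$. The resulting tester is non-adaptive and
one-sided.

If $f$ is only measurable for the completion of $\mu$, it agrees $\mu$-almost everywhere with a Borel function. The law of
each query is absolutely continuous with respect to $\mu$, so the rejection probability is the same. \qed

\begin{remark}
The tester above evaluates the quantiles of $\mu$. In the setting of~\cite{BCS23b}, samples from the $\mu_i$ suffice.
By~\cite[Theorem 1.4]{BCS20}, if $d$ is a large enough constant or more, $\mu$ is a Lebesgue integrable product
distribution, and $f$ is $\eps$-far, then the restriction of $f$ to the grid formed by $\lceil(d/\eps)^8\rceil$ samples
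from each $\mu_i$ has expected distance at least $\eps/2$ to monotonicity. Run Algorithm~\ref{alg:main} with parameter
$\eps/2$ on such a grid. Lemma~\ref{lem:chain} and~\eqref{eq:reject} are linear in $\eps_f$ and $m$, so they can be
averaged over the grid. The rejection probability is again $\Omega(\eps^2/(\sqrt d\log d))$.
\end{remark}

\section{Proof of the Lower Bound, Theorem~\ref{thm:lower}}\label{sec:lower}

Fix $\gamma$. All $o(1)$ terms below are as $d\to\infty$, uniformly in $n$ and $\eps$. Let
$\Lambda:=\eps\sqrt d\ge d^\gamma$, and let $\cW$ be the set of powers of two in $[\Lambda^{2/3},\Lambda^{5/6}]$.
Then $|\cW|=\Omega(\gamma\log d)$. For $x,y\in\{0,1\}^d$, we write $|x|$ for the Hamming weight, and $\diff(x,y)$ for the
set of coordinates where $x$ and $y$ differ.

\subsection{The Hard Distribution}

Define the monotone map $\pi:[n]^d\to\{0,1\}^d$ by $\pi(z)_i:=\one[z_i>\lceil n/2\rceil]$. For uniform $z$, the bits of
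$\pi(z)$ are independent with mean $p:=\lfloor n/2\rfloor/n\in[1/3,1/2]$. Let $K\ge1$ be an absolute constant chosen
below, and let $\eps_0:=1/(2\sqrt K)$. Draw a function as follows.
\begin{enumerate}[noitemsep]
\item Choose $\Delta\in\cW$ uniformly, and set $\alpha:=K\eps^2/\Delta^2\le\Delta^{-2}$.
\item Form $S\subseteq[d]$ by including each coordinate independently with probability $\alpha$.
\item Choose $\theta\in[0,\sqrt d]$ uniformly.
\item Let $L(x):=\sum_{i\notin S}(x_i-p)-\Delta\sum_{i\in S}(x_i-p)$ and $f(x):=\one[L(x)>\theta]$. Output $f\circ\pi$.
\end{enumerate}

\begin{claim}\label{clm:far}
For a suitable $K$, the function $f\circ\pi$ is $\eps$-far with probability $1-o(1)$.
\end{claim}

\begin{proof}
We have $\alpha d\ge\Lambda^{1/3}$, so $\alpha d/2\le|S|\le2\alpha d\le d/2$ with probability $1-o(1)$. Fix such an $S$ and
any $\theta$. Write $L=L^+-L^-$, where $L^+:=\sum_{i\notin S}(x_i-p)$. The standard deviation
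$\nu=\Delta\sqrt{|S|p(1-p)}$ of $L^-$ satisfies $\sqrt K\Lambda/3\le\nu\le\sqrt d$.

By the local limit theorem for binomials, there is an absolute constant $c_0\in(0,1)$ such that each possible value of
$L^+$ in $[-2\sqrt d,2\sqrt d]$ has probability at least $c_0/\sqrt d$. As $\nu\ge1$, we get
$\Pr[|L^+-\theta|\le\nu]\ge c_0\nu/\sqrt d$.

Fix the coordinates outside $S$ so that $|L^+-\theta|\le\nu$. The restriction $f'$ of $f\circ\pi$ is nonincreasing. It
equals $1$ when $L^-<-\nu$ and $0$ when $L^->\nu$. By the central limit theorem, its mean $u$ lies in $[0.1,0.9]$.
Harris's inequality~\cite{Har60} says that a nonincreasing and a nondecreasing function of independent variables are
nonpositively correlated. So any monotone Boolean $g$ with mean $v$ satisfies
\[
\Pr[f'\ne g]=u+v-2\EX[f'g]\ge u(1-v)+v(1-u)\ge0.1 .
\]
Hence the distance of $f\circ\pi$ to monotonicity is at least $0.1c_0\nu/\sqrt d\ge c_0\sqrt K\eps/30$.
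Take $K:=(30/c_0)^2$.
\end{proof}

Answers containing no violation extend to a monotone function, so a one-sided tester rejects only when it queries a
violation. Moreover, $\pi$ maps violations of $f\circ\pi$ to violations of $f$. Consider a non-adaptive, one-sided tester
making $q$ queries. We may assume $q\le d^2$, since otherwise the theorem holds. By Claim~\ref{clm:far} and averaging over
the coins of the tester, there is a fixed set $Q\subseteq\{0,1\}^d$ with $|Q|\le q$ that contains a violation of $f$ with
probability at least $2/3-o(1)$. So Theorem~\ref{thm:lower} follows from the next lemma.

\begin{lemma}\label{lem:lower}
A fixed set $Q\subseteq\{0,1\}^d$ of size at most $q\le d^2$ contains a violation of $f$ with probability at most
$o(1)+O_\gamma\big(\eps^2q/(\sqrt d\log d)\big)$.
\end{lemma}

\subsection{Violations Are Short}

Let $D:=\lceil\Lambda\rceil$ and $C:=\lceil18/\gamma\rceil$. Let $\cG$ be the event that
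\[
|S\cap\diff(x,y)|\le C\,\big\lceil|\diff(x,y)|/D\big\rceil\qquad\text{for all }x,y\in Q .
\]

\begin{claim}\label{clm:short}
$\Pr[\cG]=1-o(1)$. If $\cG$ holds, then every violation $x\prec y$ in $Q$ has $|y|-|x|\le2C\Delta$.
\end{claim}

\begin{proof}
Split each set $\diff(x,y)$ into $\lceil|\diff(x,y)|/D\rceil$ blocks of size at most $D$. There are at most $d^5$ blocks
in all. Each contains $C$ or more elements of $S$ with probability at most
$(D\alpha)^C\le(2\Lambda^{-1/3})^C\le2^Cd^{-6}$. A union bound proves the first statement.

Let $x\prec y$ be a violation, and let $\ell:=|y|-|x|$. Then $0>L(y)-L(x)=\ell-(\Delta+1)|S\cap\diff(x,y)|$. Under $\cG$,
this gives $\ell<2C\Delta\lceil\ell/D\rceil$. If $\ell>D$, we would get $D<4C\Delta\le4C\Lambda^{5/6}$, which is false for
large $d$. So $\ell\le D$, and then $\ell<2C\Delta$.
\end{proof}

\subsection{One Forest for All Scales}

We group the points of $Q$ using auxiliary randomness $(B,u)$ that is independent of $\Delta,S,\theta$. The set
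$B\subseteq[d]$ contains each coordinate independently with probability $\Lambda^{-9/10}$; this is the bit sampling hash
of~\cite{IM98}. Let $w$ be the least power of two that is at least $20C$, and let $R:=w\max\cW$. The offset $u$ is uniform
in $\{0,\ldots,R-1\}$.

\begin{definition}
For a power of two $r\le R$, the graph $G_r$ on $Q$ joins $x\prec y$ if they agree on $B$ and
$\lfloor(|x|+u)/r\rfloor=\lfloor(|y|+u)/r\rfloor$. For a component $\Gamma$ of $G_r$, let $J(\Gamma)$ be the set of
coordinates that are not constant on $\Gamma$. Let $V_r:=\sum_\Gamma|J(\Gamma)|$.
\end{definition}

\begin{claim}\label{clm:forest}
For every $(B,u)$, $\ \sum_rV_r/r\le2q$, where $r$ ranges over the powers of two up to $R$.
\end{claim}

\begin{proof}
Let $c_r$ be the number of components of $G_r$. The graph $G_1$ has no edges, so $V_1=0$ and $c_1\le q$. For $r\ge2$ we
have $G_{r/2}\subseteq G_r$, and the components of $G_r$ arise from those of $G_{r/2}$ by $c_{r/2}-c_r$ merges along edges
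of $G_r$. When $\Gamma$ and $\Gamma'$ merge along $(x,y)$,
\[
J(\Gamma\cup\Gamma')\subseteq J(\Gamma)\cup J(\Gamma')\cup\diff(x,y),\qquad\text{and}\qquad|\diff(x,y)|<r .
\]
Hence $V_r/r\le\frac12\cdot V_{r/2}/(r/2)+(c_{r/2}-c_r)$. Summing over $r$ gives
$\sum_rV_r/r\le\frac12\sum_rV_r/r+q$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}

Let $\cB$ be the event that any two points of $Q$ agreeing on $B$ differ in at most $D$ coordinates. It fails with
probability at most $d^4\exp(-\Lambda^{1/10})=o(1)$. Let $\mathcal V$ be the event that $Q$ contains a violation, and
$\mathcal V'$ the event that some edge of $G_{w\Delta}$ is a violation.

First fix $\Delta,S,\theta$ for which $\mathcal V$ and $\cG$ hold, and fix one violation $x\prec y$ in $Q$. By
Claim~\ref{clm:short}, $x$ and $y$ differ in at most $2C\Delta$ coordinates. They disagree on $B$ with probability at most
$2C\Delta\Lambda^{-9/10}=o(1)$. The offset separates them at scale $w\Delta$ with probability at most $2C/w\le0.1$.
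Therefore
\begin{equation}\label{eq:capture}
\Pr[\mathcal V'\cap\cG\cap\cB]\ge0.8\,\Pr[\mathcal V\cap\cG].
\end{equation}

Next fix $\Delta$, and fix $(B,u)$ for which $\cB$ holds. Consider a component $\Gamma$ of $G_{w\Delta}$. It can contain a
violation only if $S$ meets $J(\Gamma)$ and $\min_\Gamma L\le\theta<\max_\Gamma L$. The first event has probability at
most $\alpha|J(\Gamma)|$. Any $x,y\in\Gamma$ agree on $B$, so they differ in at most $D$ coordinates, and their weights
differ by less than $w\Delta$. Thus for every $S$ satisfying $\cG$,
\[
|L(x)-L(y)|\le\big||x|-|y|\big|+(\Delta+1)\,|S\cap\diff(x,y)|\le w\Delta+2C\Delta\le2w\Delta .
\]
Given such an $S$, the second event has probability at most $2w\Delta/\sqrt d$ over $\theta$. Summing over components,
\[
\Pr[\mathcal V'\cap\cG\mid\Delta,B,u]\le\alpha V_{w\Delta}\cdot\frac{2w\Delta}{\sqrt d}
=\frac{2Kw^2\eps^2}{\sqrt d}\cdot\frac{V_{w\Delta}}{w\Delta}.
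\]
Average over $\Delta\in\cW$ and apply Claim~\ref{clm:forest}. This gives
$\Pr[\mathcal V'\cap\cG\cap\cB]\le4Kw^2\eps^2q/(|\cW|\sqrt d)$. By~\eqref{eq:capture} and Claim~\ref{clm:short},
\[
\Pr[\mathcal V]\le o(1)+\frac{5Kw^2\eps^2q}{|\cW|\sqrt d}.
\]
Since $w=O(1/\gamma)$ and $|\cW|=\Omega(\gamma\log d)$, the lemma follows, and with it Theorem~\ref{thm:lower}. \qed

\begin{thebibliography}{CCCPS25}
\small
\bibitem[BCGM12]{BCGM12} J. Bri\"et, S. Chakraborty, D. Garc\'ia-Soriano, and A. Matsliah.
Monotonicity testing and shortest-path routing on the cube. \emph{Combinatorica}, 32(1):35--53, 2012.
\bibitem[BCS18]{BCS18} H. Black, D. Chakrabarty, and C. Seshadhri.
A $o(d)\cdot\mathrm{polylog}\,n$ monotonicity tester for Boolean functions over the hypergrid $[n]^d$. In \emph{SODA}, 2018.
\bibitem[BCS20]{BCS20} H. Black, D. Chakrabarty, and C. Seshadhri.
Domain reduction for monotonicity testing: A $o(d)$ tester for Boolean functions in $d$-dimensions. In \emph{SODA}, 2020.
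\bibitem[BCS23a]{BCS23a} H. Black, D. Chakrabarty, and C. Seshadhri.
Directed isoperimetric theorems for Boolean functions on the hypergrid and an $\otilde(n\sqrt d)$ monotonicity tester.
In \emph{STOC}, 2023.
\bibitem[BCS23b]{BCS23b} H. Black, D. Chakrabarty, and C. Seshadhri.
A $d^{1/2+o(1)}$ monotonicity tester for Boolean functions on $d$-dimensional hypergrids. In \emph{FOCS}, 2023.
arXiv:2304.01416.
\bibitem[BKKM23]{BKKM23} M. Braverman, S. Khot, G. Kindler, and D. Minzer.
Improved monotonicity testers via hypercube embeddings. In \emph{ITCS}, 2023.
\bibitem[BRY14]{BRY14} P. Berman, S. Raskhodnikova, and G. Yaroslavtsev. $L_p$-testing. In \emph{STOC}, 2014.
\bibitem[CCCPS25]{CCCPS25} M. Chen, X. Chen, H. Cui, W. Pires, and J. Stockwell.
Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558, 2025.
\bibitem[CDST15]{CDST15} X. Chen, A. De, R. Servedio, and L.-Y. Tan.
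Boolean function monotonicity testing requires (almost) $n^{1/2}$ non-adaptive queries. In \emph{STOC}, 2015.
\bibitem[CS16]{CS16} D. Chakrabarty and C. Seshadhri.
An $o(n)$ monotonicity tester for Boolean functions over the hypercube. \emph{SIAM J. Comput.}, 45(2):461--472, 2016.
\bibitem[CST14]{CST14} X. Chen, R. Servedio, and L.-Y. Tan.
New algorithms and lower bounds for monotonicity testing. In \emph{FOCS}, 2014.
\bibitem[CWX17]{CWX17} X. Chen, E. Waingarten, and J. Xie.
Beyond Talagrand functions: New lower bounds for testing monotonicity and unateness. In \emph{STOC}, 2017.
\bibitem[DGL+99]{DGLRRS99} Y. Dodis, O. Goldreich, E. Lehman, S. Raskhodnikova, D. Ron, and A. Samorodnitsky.
Improved testing algorithms for monotonicity. In \emph{RANDOM}, 1999.
\bibitem[Fer24]{Fer24} R. Ferreira Pinto Jr.
Directed isoperimetry and monotonicity testing: A dynamical approach. In \emph{FOCS}, 2024. arXiv:2404.17882.
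\bibitem[FF25]{FF25} Y. Fei and R. Ferreira Pinto Jr.
On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685, 2025.
\bibitem[FLN+02]{FLNRRS02} E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, and A. Samorodnitsky.
Monotonicity testing over general poset domains. In \emph{STOC}, 2002.
\bibitem[GGL+00]{GGLRS00} O. Goldreich, S. Goldwasser, E. Lehman, D. Ron, and A. Samorodnitsky.
Testing monotonicity. \emph{Combinatorica}, 20(3):301--337, 2000.
\bibitem[Har60]{Har60} T. E. Harris.
A lower bound for the critical probability in a certain percolation process.
\emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.
\bibitem[IM98]{IM98} P. Indyk and R. Motwani.
Approximate nearest neighbors: Towards removing the curse of dimensionality. In \emph{STOC}, 1998.
\bibitem[Kac54]{Kac54} M. Kac.
Toeplitz matrices, translation kernels and a related problem in probability theory.
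\emph{Duke Math. J.}, 21:501--509, 1954.
\bibitem[Kin62]{Kin62} J. F. C. Kingman.
Some inequalities for the queue GI/G/1. \emph{Biometrika}, 49:315--324, 1962.
\bibitem[KMS18]{KMS18} S. Khot, D. Minzer, and M. Safra.
On monotonicity testing and Boolean isoperimetric-type theorems. \emph{SIAM J. Comput.}, 47(6):2238--2276, 2018.
Preliminary version in \emph{FOCS}, 2015.
\bibitem[Led94]{Led94} M. Ledoux.
A simple analytic proof of an inequality by P. Buser. \emph{Proc. Amer. Math. Soc.}, 121:951--959, 1994.
\bibitem[R\"us09]{Rus09} L. R\"uschendorf.
On the distributional transform, Sklar's theorem, and the empirical copula process.
\emph{J. Statist. Plann. Inference}, 139:3921--3927, 2009.
\bibitem[Spi56]{Spi56} F. Spitzer.
A combinatorial lemma and its application to probability theory. \emph{Trans. Amer. Math. Soc.}, 82:323--339, 1956.
\end{thebibliography}

\appendix
\section{Deferred Proofs}\label{sec:deferred}

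\subsection{Inversions: Proof of Claim~\ref{clm:line}}

Fix $M(h)$ inversions with distinct endpoints, and let $(s,t)$ be one of them. For each $r$ with $s\le r\le t$, either
$h_r=0$ and $(s,r)$ is an inversion, or $h_r=1$ and $(r,t)$ is an inversion. Both have length at most $t-s$. Hence
\[
\sum_{r>s}\frac{h_s(1-h_r)}{r-s}+\sum_{r<t}\frac{h_r(1-h_t)}{t-r}\ge\frac{t-s+1}{t-s}\ge1 .
\]
Sum over the chosen inversions. Any inversion of $h$ appears at most once through its left endpoint and at most once
through its right endpoint. \qed

\subsection{Drift: Proof of Claim~\ref{clm:drift}}

If $u$ is uniform in $[0,1)$ and $\beta$ is fixed, then $u+(1-u)\beta$ is uniform in $[\beta,1)$. So after one step, the
coordinate that moved has density
\[
\varrho(z)=\int_\eta^1\frac{\one[\beta\le z]}{1-\beta}\cdot\frac{d\beta}{H\beta}
=\frac{\big(\omega(z)-\omega(\eta)\big)_+}{H},\qquad\text{where}\quad\omega(z):=\ln\frac z{1-z}.
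\]
For uniform $z$, the variable $\omega(z)$ is standard logistic, with variance $\pi^2/3<4$. A $1$-Lipschitz map does not
increase variance, so $\varrho(z)$ has mean $1$ and variance at most $4/H^2$. The density of $X_1$ at $z\in\UU$ is
$\frac1d\sum_i\varrho(z_i)$. By Cauchy--Schwarz, its total variation distance from uniform is
\[
\frac12\,\EX_z\Big|\frac1d\sum_{i=1}^d\big(\varrho(z_i)-1\big)\Big|\le\frac12\sqrt{\frac4{H^2d}}=\frac1{H\sqrt d}.
\]
Applying a step to two distributions does not increase their distance. So the laws of $X_{j+1}$ and $X_j$ are also within
$1/(H\sqrt d)$, for every $j$. The triangle inequality completes the proof. \qed

\subsection{The Tail Bound: Proof of Claim~\ref{clm:tail}}

We reproduce the classical arguments of~\cite{Kac54,Spi56,Kin62}. Let $Y_j:=y_j-\lambda$ and $S_k:=Y_1+\cdots+Y_k$.
It suffices to show that $\sum_k\EX(S_k)_+/k\le1/(2\lambda)$, and then to apply this bound to both $y_j$ and $-y_j$.

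Let $W_k:=\max_{0\le j\le k}S_j$ and $W'_{k-1}:=\max_{1\le j\le k}(S_j-S_1)$. Then $W_k=(Y_1+W'_{k-1})_+$, and
$W'_{k-1}$ is independent of $Y_1$. A cyclic shift of the $Y_j$ shows that $(W'_{k-1},S_k)$ has the same law as
$(W_{k-1},S_k)$. If $S_k\le0$ then $W_k=W_{k-1}$, and if $S_k>0$ then $W_k=Y_1+W'_{k-1}$. Therefore
\[
\EX W_k-\EX W_{k-1}=\EX\big[Y_1\one[S_k>0]\big]=\EX(S_k)_+/k .
\]
So the partial sums of our series are the numbers $\EX W_k$.

Let $I:=W_k-(Y_1+W'_{k-1})$. Then $IW_k=0$, and $\EX I=\lambda+\EX W_k-\EX W_{k-1}\ge\lambda$. It follows that
\[
\EX W_{k-1}^2+\lambda^2\le\EX W_k^2+\EX I^2=\EX(Y_1+W'_{k-1})^2\le\EX W_{k-1}^2-2\lambda\,\EX W_{k-1}+1+\lambda^2 .
\]
Hence $\EX W_{k-1}\le1/(2\lambda)$ for every $k$. \qed

\end{document}
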